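\documentclass[10pt,a4paper,leqno]{amsart}
\usepackage[a4paper,top=3.5cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\wC}{\widetilde C}
\newcommand{\hG}{\widehat G}
\newcommand{\sD}{\mathsf D}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[teo]{Definition}
\newtheorem{example}[teo]{Example}
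\theoremstyle{remark}
\newtheorem*{conventions*}{Conventions}
\numberwithin{equation}{section}

\title[The Torelli theorem up to finite index]{The Torelli theorem up to finite index \\ and curves on quotients of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Torelli's theorem recovers a complex curve from the polarised Hodge structure on its first homology lattice. We prove that in large genus a sublattice of bounded index is enough: for every $N$, two curves of sufficiently large genus whose Jacobians have a common polarised cover of degree at most $N$ are isomorphic. The curves are not assumed to be general. For Jacobians of Picard number one, genus $4N$ suffices. As applications, we describe the abelian subvarieties of bounded degree in Jacobians, and a Hilbert scheme of curves on the quotient of a Jacobian by a small finite group.
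\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection*{Main result}
Let $C$ and $C'$ be smooth complex curves of genus $g\geq 2$, with Jacobians $J$ and $J'$. By an \emph{isometry} we mean an isomorphism of rational Hodge structures
\[
\varphi\colon H_1(C,\Q)\to H_1(C',\Q)
\]
preserving the intersection forms. Its \emph{index} is the index of $H_1(C,\Z)\cap\varphi^{-1}H_1(C',\Z)$ in $H_1(C,\Z)$. An isometry of index at most $N$ exists if and only if there are isogenies
\[
J\longleftarrow A\longrightarrow J'
\]
of degree at most $N$ under which the two principal polarisations have the same pullback.

Torelli's theorem says that an isometry of index one is, up to sign, induced by an isomorphism of curves. For larger index the curves need not be isomorphic, as one sees already in genus $2$ and $3$. Our main result (Theorem \ref{thm:main} below) is that, for a given index, this failure is confined to bounded genus.

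\begin{theorem}\label{thm:A}
For every $N\geq 1$ there are integers $g_0(N)$ and $c(N)$ with the following property. If two curves $C$ and $C'$ of genus $g\geq g_0(N)$ admit an isometry $\varphi$ of index at most $N$, then
\[
C\,\cong\, C'.
\]
More precisely, there are an isomorphism $f\colon C\to C'$ and a sign $\varepsilon$ such that either $\varphi=\varepsilon f_\ast$, or $\varphi=\varepsilon f_\ast$ on $\ker\pi_\ast$ for some cover $\pi\colon C\to H$ with $\deg\pi\leq c(N)$ and $1\leq g(H)\leq c(N)$.
\end{theorem}

The second alternative does occur (Example \ref{ex:reflection}). Our proof does not give a useful value of $g_0(N)$ for arbitrary curves. When the N\'eron--Severi group is as small as possible, it gives a linear one (Theorem \ref{thm:linear}).

\begin{theorem}\label{thm:B}
Suppose $J$ has Picard number one. Then every isometry $H_1(C,\Q)\to H_1(C',\Q)$ of index at most $g/4$ equals $\pm f_\ast$ for an isomorphism $f\colon C\to C'$.
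\end{theorem}

\subsection*{Interpretation}
Isometries of index $N$ define a Hecke correspondence on the moduli space $\mathcal A_g$ of principally polarised abelian varieties. For $N$ prime, it is the symplectic analogue of Kneser's neighbour relation on lattices. The image of the Torelli morphism
\[
\tau_g\colon\mathcal M_g\to\mathcal A_g
\]
has dimension $3g-3$, which for large $g$ is far less than half of $\dim\mathcal A_g$. So it is not expected to meet its Hecke translates. The results on such intersections that we know of give upper bounds for their dimension, see Section \ref{sec:earlier}. Theorem \ref{thm:A} accounts for all their points, isolated ones included. For $N\geq 2$ and $g\geq g_0(N)$, the correspondence never joins two different Jacobians, and it joins a Jacobian to itself only if the curve is a cover of bounded degree of a curve of bounded positive genus.

\subsection*{Abelian subvarieties and Hilbert schemes}
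The Jacobian of a smooth curve is not a product of principally polarised abelian varieties. Our first application (Theorem \ref{thm:sub}) says that it is not even close to being a product of two large factors. Define the \emph{degree} of an abelian subvariety $P\subset J$ to be $\chi(P,\Theta|_P)$.

\begin{theorem}\label{thm:C}
For every $\delta\geq 1$ there is an integer $c'(\delta)$ with the following property. Let $g\geq c'(\delta)$, and let $0\neq P\subsetneq J$ be an abelian subvariety of degree at most $\delta$. Then either $P$ or its complementary abelian subvariety is contained in $\pi^\ast\Pic^0H$, for a cover $\pi\colon C\to H$ with $\deg\pi$ and $g(H)$ at most $c'(\delta)$.
\end{theorem}

The second application returns to the starting point of this work. Ricolfi \cite{Ricolfi} related the fibres of $\tau_g$ to the Hilbert scheme of the Abel--Jacobi curve $C\subset J$. For hyperelliptic $C$ he showed that the relevant component is $J\times R_g$, where
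\[
R_g=\Spec\C[s_1,\dots,s_{g-2}]/(s_1,\dots,s_{g-2})^2.
\]
On a quotient $X$ of $J$ by a finite group, Torelli's theorem no longer tells us which curves of genus $g$ are homologous to $C$. Theorem \ref{thm:B} does, and under its hypotheses we show in Theorem \ref{thm:hilb} that the Hilbert scheme of all such smooth curves is $X\sqcup X$ or $X\times R_g$.

\subsection*{Method}
On the common cover $A$, the theta function of $C'$ is a linear combination of $N$ translates of the theta function of $C$. If $g\geq 4N$, all of them vanish on an \'etale cover of a symmetric product of $C$. Along this cover the derivative of the theta function of $C'$ factors, by Riemann's description of the Gauss map. If the factorisation descends to $C$, it yields a correspondence between $C'$ and $C$ which is compatible with a pencil on $C$. We show that it always descends up to an error whose rank is bounded in terms of $N$. We then extract an isomorphism from the matrix of the correspondence on a fibre of the pencil.

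\begin{conventions*}
We work over $\C$. Curves are smooth, projective and connected, and line bundles on them are written additively. We denote by $C^{(n)}$ the symmetric product, by $W^r_d\subset\Pic^dC$ the Brill--Noether loci, and we put $W_d=W^0_d$ and $\Theta=W_{g-1}$. Homology has rational coefficients unless we say otherwise, and $\alpha^\dagger$ is the adjoint of a map $\alpha$ for the intersection forms. A divisor $D$ on a product of curves $B\times C$ defines a morphism $B\to\Pic C$, $b\mapsto D_b$, and hence a map $D_\ast\colon H_1(B)\to H_1(C)$. The transposed divisor induces $D_\ast^\dagger$, and fibres of either projection induce zero \cite[\S 11.5]{BL}.
\end{conventions*}

\section{Isogenies of Jacobians and the Torelli problem}

Here we place the problem among earlier results, and we give two examples which limit what can be true.

\subsection{Torelli theorems}\label{sec:earlier}
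We use the classical theorem in the following form.

\begin{teo}[Torelli, see {\cite[Theorem 12.1]{Milne}}]\label{thm:torelli}
Every isometry of index one equals $\pm f_\ast$ for an isomorphism $f\colon C\to C'$.
\end{teo}

For sufficiently general curves much more is known. Bardelli and Pirola \cite{BP} proved that a very general Jacobian of dimension $g\geq 4$ is not isogenous to any other Jacobian. Marcucci, Naranjo and Pirola \cite{MNP} proved the same for a very general point of any subvariety of $\mathcal M_g$ of codimension $k$, provided $g>3k+4$. Very general hyperelliptic Jacobians are treated in \cite{NP,dGFS}. These theorems apply to all isogenies at once, but their proofs require the curves to move in a large family. Ours applies to every curve, at the price of a bound on the index.

Two ideas used below come from earlier work. The reducibility of certain divisors on $\Theta$ and the Gauss map underlie the proofs of Theorem \ref{thm:torelli} by Weil \cite{Weil}, Andreotti \cite{Andreotti} and Martens \cite{Martens}. The idea of looking for the curve in the base locus of a non-principal polarisation appears in work on ramified Prym varieties, notably that of Naranjo and Ortega \cite{NO}.

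\subsection{Two examples}

\begin{example}\label{ex:reflection}
Let $\pi\colon C\to H$ be a cover of degree $d\geq 3$ of a curve of genus $h\geq 1$, with $\pi_\ast$ surjective on integral homology. The reflection $1-\frac2d\pi^\ast\pi_\ast$ is an isometry of $H_1(C)$. Its index is greater than $1$ and at most $d^{2h}$, whereas the genus of $C$ can be arbitrarily large. So the second alternative in Theorem \ref{thm:A} is necessary, and so is some hypothesis on $J$ in Theorem \ref{thm:B}.
\end{example}

\begin{example}
The following instance of Sunada's construction \cite{Sunada} shows that some bound on the index is needed even in large genus. Take a Galois cover of $\PP^1$ with group $\mathrm{PGL}_3(\mathbb F_4)$, branched at many general points. Let $C$ and $C'$ be the covers of degree $21$ given by the actions on the points and on the lines of $\PP^2(\mathbb F_4)$. The incidence correspondence $D$ satisfies $D_\ast^\dagger D_\ast=4$, so $\frac12D_\ast$ is an isometry of index at most $4^g$.

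Both actions are primitive. Hence for $g>400$ the maps of degree $21$ to $\PP^1$ are unique, by the Castelnuovo--Severi inequality. As the branch points are general, an isomorphism $C\cong C'$ would be an isomorphism over $\PP^1$. But the two actions are not isomorphic, so $C\not\cong C'$.
\end{example}

\section{Theta functions and pencils}

This section sets up the objects used in both proofs. We fix an isometry $\varphi$ of index $N$, and we assume that
\[
g\geq 4N.
\]

\subsection{The common cover}
Use $\varphi$ to write $J=V/\Lambda$ and $J'=V/\Lambda'$ with the same vector space $V$. In particular $V^\vee=H^0(C',K_{C'})$. Put
\[
A=V/(\Lambda\cap\Lambda'),\qquad G=\Lambda/(\Lambda\cap\Lambda')\subset A,\qquad \hG=(\Lambda+\Lambda')/\Lambda\subset J.
\]
Since $\Lambda$ and $\Lambda'$ are self-dual, $\Lambda+\Lambda'$ is the dual lattice of $\Lambda\cap\Lambda'$. Thus $\hG$ has order $N$, and the principal polarisation identifies it with the kernel of $\Pic^0J\to\Pic^0A$.

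Let $v\colon A\to\Pic^{g-1}C$ be a translate of the projection $A\to J=A/G$, and let $L=v^\ast\OO(\Theta)$. Then $v_\ast L$ is the direct sum of the line bundles $\OO(\Theta-\eta)$, for $\eta\in\hG$. So $H^0(A,L)$ has a basis $(\vartheta_\eta)_{\eta\in\hG}$ with $\dv\vartheta_\eta=v^\ast(\Theta-\eta)$. These sections are eigenvectors of $G$ with distinct characters, and $\vartheta_0$ is the invariant one.

Since $\varphi$ is an isometry, there is a translate $v'\colon A\to\Pic^{g-1}C'$ of the projection $A\to J'$ such that $v'^\ast\Theta'\in|L|$. Write an equation of this divisor as
\begin{equation}\label{eq:theta}
\vartheta'=\sum_{\eta\in\hG}c_\eta\vartheta_\eta .
\end{equation}
Translating $v$ by an element of $\hG$ and rescaling, we can assume that $c_0=1$.

\begin{definition}
A line bundle $e$ on $C$ of degree $g-1-n$ is \emph{admissible} if $n\geq 3$, $h^0(e)=1$, and $h^0(e+\eta)>0$ for all $\eta\in\hG$. We denote by $m$ the least integer such that $W_m$ contains a coset of $\hG$.
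\end{definition}

\begin{lemma}\label{lem:exist}
There is an admissible line bundle of degree $m$, and $n=g-1-m$ satisfies $n\geq g/2N$.
\end{lemma}

\begin{proof}
Let $s=\lfloor g/N\rfloor\geq 4$. The class of $W_{g-s}$ is $\Theta^s/s!$, and its $N$-th power is nonzero. So any $N$ translates of $W_{g-s}$ meet. Thus $m\leq g-s$, and $n\geq s-1\geq\max(3,g/2N)$. Take a coset of $\hG$ in $W_m$. If all its elements had $h^0\geq 2$, we could subtract a point and contradict the minimality of $m$. So one of them has $h^0=1$.
\end{proof}

\subsection{The derivative of the theta function}
Let $\ell\in\Pic^{g-2}C$ satisfy $h^0(\ell)=1$, so that $|K_C-\ell|$ is a pencil. The curve $\ell+C$ lies in $\Theta$ but not in its singular locus, and $\OO(\Theta)$ restricts to $K_C-\ell$ on it. The differential of an equation of $\Theta$ therefore restricts to a nonzero element
\[
\sigma_\ell\in V^\vee\otimes H^0(C,K_C-\ell)=H^0\bigl(C'\times C,\,K_{C'}\boxtimes(K_C-\ell)\bigr).
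\]
We let $I_\ell\subset C'\times C$ be its divisor. We also let
\[
\rho\colon\wC\to C
\]
be the pullback of $v$ along $x\mapsto\ell+x$. This is a connected \'etale $G$-cover, and $\rho_\ast\OO_{\wC}=\bigoplus_{\eta\in\hG}\eta$.

\begin{prop}\label{prop:split}
Let $e$ be admissible of degree $g-1-n$, let $F\in C^{(n-1)}$, and suppose that $\ell=e+F$ satisfies $h^0(\ell)=1$. Then there is a section $\omega$ of $K_{C'}\boxtimes\rho^\ast(K_C-\ell)$ on $C'\times\wC$ whose $G$-invariant part is the pullback of $\sigma_\ell$, and a decomposition $\dv\omega=S+T$ into effective divisors, such that:
\begin{itemize}
\item[(i)] $S_\ast=\rho^\ast\varphi^{-1}$;
\item[(ii)] for each $\gamma\in G$ there is $\tau_\gamma\in J[N^2]$ with $\gamma^\ast S_p-S_p\sim\rho^\ast\tau_\gamma$ for all $p\in C'$;
\item[(iii)] if $J$ has Picard number one, the class of $S_p$ lies in $\rho^\ast\Pic C$ for all $p\in C'$.
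\end{itemize}
\end{prop}

\begin{proof}
Let $Y$ be the fibre product of $v$ with the map $C^{(n)}\to\Pic^{g-1}C$, $E\mapsto e+E$. It is a connected \'etale $G$-cover of $C^{(n)}$, and it contains $\wC$ as the preimage of the curve $F+C$. Let $j\colon Y\to A$ be the projection.

Since $e$ is admissible, every $\vartheta_\eta$ vanishes on $j(Y)$. By \eqref{eq:theta}, so does $\vartheta'$. Its differential along $j(Y)$ is then a well defined element
\[
\omega\in V^\vee\otimes H^0(Y,j^\ast L)=H^0(C'\times Y,K_{C'}\boxtimes j^\ast L).
\]
The invariant part of $\omega$ is the differential of $\vartheta_0$, which restricts to the pullback of $\sigma_\ell$ on $C'\times\wC$. In particular $\omega$ is nonzero on $C'\times\wC$.

Consider the dense open set of those $y\in Y$ for which $\omega(\cdot,y)\neq 0$. For such $y$, the point $M=v'j(y)$ is a smooth point of $\Theta'$, so $h^0(M)=1$. The tangent hyperplane to $\Theta'$ at $M$ is defined by the product of the generators of $H^0(M)$ and $H^0(K_{C'}-M)$ \cite[Chapter VI, \S\S 1--2]{ACGH}. Hence $\omega(\cdot,y)$ vanishes on the unique divisor in $|M|$. These divisors form a family over our open set. Let $S\subset C'\times Y$ be its closure, and put $T=\dv\omega-S\geq 0$. The objects in the statement are the restrictions of $\omega$, $S$ and $T$ to $C'\times\wC$. The transpose of $S$ corresponds to the morphism $v'j\colon\wC\to\Pic^{g-1}C'$, so it induces $\varphi\rho_\ast$. Taking adjoints gives (i).

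For the other two assertions we compute $\Pic Y$. Fix $x_0\in C$, and let $\xi$ be the pullback to $Y$ of the divisor $x_0+C^{(n-1)}$. Adding $x_0$ embeds $C^{(i)}$ in $C^{(i+1)}$ as an ample divisor \cite[Chapter VII, \S 2]{ACGH}. The corresponding \'etale covers form a chain $Y=Y_n\subset Y_{n+1}\subset\cdots$ of smooth ample divisors. For $i\geq 2g-1$, the variety $Y_i$ is a projective bundle over $A$, in which $Y_{i-1}$ is a relative hyperplane class. Since $n\geq 3$, the Lefschetz theorem for Picard groups \cite[Example 3.1.25]{Lazarsfeld} gives
\[
\Pic Y=\Z\xi\oplus j^\ast\Pic A.
\]
Write $\OO(S)|_{\{p\}\times Y}=\OO(a\xi)\otimes j^\ast\mathcal B_p$. The class of $\mathcal B_p$ in $\NS(A)$ does not depend on $p$. Hence neither does $\gamma^\ast\mathcal B_p\otimes\mathcal B_p^{-1}\in\Pic^0A$, and this line bundle is killed by $N$, by the theorem of the square. It is therefore the pullback of an $N^2$-torsion line bundle on $J$. Restricting to $\wC$ gives (ii).

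Finally, suppose that $J$ has Picard number one. Since $\chi(L)=N<2^g$, the class of $L$ is not divisible, so it generates $\NS(A)$. Thus every line bundle on $A$ is a pullback under $v$, and (iii) follows.
\end{proof}

\subsection{The pencil}
We need some information on the pencil $|K_C-\ell|$ when $F$ is general.

\begin{lemma}\label{lem:pencil}
Let $e$ be admissible of degree $g-1-n$, and let $F\in C^{(n-1)}$ be general. Then $h^0(e+F)=1$, and the morphism $\lambda\colon C\to\PP^1$ defined by $|K_C-e-F|$ factors as
\[
C\xrightarrow{\ k:1\ }H\xrightarrow{\ d:1\ }\PP^1,
\]
where $H$ is a curve of some genus $h$, and:
\begin{itemize}
\item[(i)] $kd\leq g-(k-1)(n-1)$;
\item[(ii)] $d\leq h+1$, and if $k=1$ then $d\geq n+1$;
\item[(iii)] if $d\geq 5$, the monodromy group of $H\to\PP^1$ contains the alternating group $\mathfrak A_d$.
\end{itemize}
\end{lemma}

\begin{proof}
We have $h^0(K_C-e)=n+1$, so $h^0(K_C-e-F)=2$ and $h^0(e+F)=1$. Let $H$ be the normalisation of the image of the map $C\to\PP^n$ defined by $|K_C-e|$. Let $k$ be the degree of $C\to H$ and $d_0$ the degree of the image. Then $kd_0\leq g-1+n$. The induced series on $H$ is complete, so $d_0\leq n+h$ by Riemann--Roch. If $k=1$, then $d_0\geq 2n$ by Clifford's theorem.

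The map $H\to\PP^1$ is the projection from $n-1$ general points of the image. By the general position theorem \cite[Chapter III, \S 1]{ACGH}, its degree is $d=d_0-n+1$. This gives (i) and (ii).

The monodromy group of a general hyperplane section is $\mathfrak S_{d_0}$ (\emph{loc.~cit.}). So, over the space of hyperplanes with $n-1$ marked points of intersection, the remaining $d$ points have monodromy group $\mathfrak S_d$. This space is birationally a $\PP^1$-bundle over $H^{n-1}$. The monodromy group of $H\to\PP^1$ is the image of the fundamental group of a general fibre, with the branch points removed, so it is normal in $\mathfrak S_d$. It is transitive because $H$ is connected. This gives (iii).
\end{proof}

\subsection{Correspondences over the line}\label{sec:line}
Let $\lambda\colon C\to\PP^1$ be defined by the pencil $|K_C-\ell|$, and let $\mathcal L$ be a line bundle on a curve $B$. A nonzero section of $\mathcal L\boxtimes(K_C-\ell)$ is a tensor of rank one or two. In the first case its divisor is a sum of fibres. In the second case it defines a finite morphism $\lambda'\colon B\to\PP^1$, and its divisor is the sum of $B\times_{\PP^1}C$ and some fibres.

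Correspondences supported on such a fibre product are described by matrices. Let $\Sigma\subset\PP^1$ be the set of branch points of $\lambda$ and $\lambda'$, let $i\colon\PP^1\setminus\Sigma\to\PP^1$ be the inclusion, and put $\Pi=\pi_1(\PP^1\setminus\Sigma)$. For a rational representation $W$ of $\Pi$ with finite image, set
\[
\HH(W)=H^1(\PP^1,i_\ast W).
\]
This functor is exact, because such representations are semisimple. If $\mu_z\in\Pi$ is a loop around $z\in\Sigma$, the Euler characteristic of $i_\ast W$ gives
\begin{equation}\label{eq:euler}
\dim\HH(W)\geq\sum_{z\in\Sigma}\codim W^{\mu_z}-2\dim W.
\end{equation}

Let $\Omega$ and $\Omega'$ be the fibres of $\lambda$ and $\lambda'$ over the base point. They are transitive $\Pi$-sets. By Poincar\'e duality, $\HH(\Q^\Omega)=H_1(C)$ and $\HH(\Q^{\Omega'})=H_1(B)$. A divisor $D$ supported on $B\times_{\PP^1}C$ defines a $\Pi$-equivariant integer matrix
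\[
\sD\colon\Z^{\Omega'}\to\Z^\Omega,\qquad [b]\mapsto D_b,
\]
with $\HH(\sD)=D_\ast$ and $\HH(\sD^{\mathsf t})=D_\ast^\dagger$. We give $\Q^\Omega$ and $\Q^{\Omega'}$ their standard inner products.

\section{Proof of the main theorems}

\subsection{Proof of Theorem \ref{thm:B}}
We begin with the case of Picard number one, where descent is immediate.

\begin{teo}\label{thm:linear}
Suppose that $J$ has Picard number one and that $\varphi$ is an isometry of index $N\leq g/4$. Then $\varphi=\pm f_\ast$ for an isomorphism $f\colon C\to C'$.
\end{teo}

\begin{proof}
By Theorem \ref{thm:torelli} it is enough to show that $N=1$. Suppose $N\geq 2$, so that $g\geq 8$. Take $e$ admissible of degree $m$ and $F$ general, put $\ell=e+F$, and apply Proposition \ref{prop:split}.

By part (iii) of that proposition, $p\mapsto S_p$ maps $C'$ to a component of $\rho^\ast\Pic C$. This component is a torsor under $J/\hG=V/(\Lambda+\Lambda')$. Let
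\[
B=\{(p,M)\in C'\times\Pic C\mid\rho^\ast M\sim S_p\},
\]
an \'etale $\hG$-cover $\rho'\colon B\to C'$. By part (i), its monodromy is the natural map $\Lambda'\to(\Lambda+\Lambda')/\Lambda$. This map is surjective, so $B$ is connected.

By the seesaw principle, the pullback of $\OO(S)$ to $B\times\wC$ comes from a line bundle $\mathcal M$ on $B\times C$ which restricts to $M$ over $(p,M)$. On $B\times\wC$ write $\omega=st$, where $s$ and $t$ are equations of the pullbacks of $S$ and $T$. Decompose $s$ and $t$ under $G$ into components
\[
s_\eta\in H^0(\mathcal M\otimes\eta),\qquad t_\eta\in H^0\bigl((K_B\boxtimes(K_C-\ell))\otimes\mathcal M^{-1}\otimes\eta^{-1}\bigr),\qquad \eta\in\hG.
\]
The invariant part $\sum s_\eta t_\eta$ of $\omega$ is nonzero, so $s_\eta t_\eta\neq 0$ for some $\eta$. Let $D\subset B\times C$ be obtained from $\dv s_\eta$ by removing all fibres. The class of $D_{(p,M)}$ differs from $M$ by a constant. Therefore the set of classes of the divisors $D_b$ is invariant under $\hG$. Moreover $D_\ast=\varphi^{-1}\rho'_\ast$, so
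\begin{equation}\label{eq:N}
D_\ast D_\ast^\dagger=N.
\end{equation}
In particular $D\neq 0$. By Section \ref{sec:line}, applied to $s_\eta t_\eta$, the divisor $D$ is a union of components of a fibre product $B\times_{\PP^1}C$. With the notation of Lemma \ref{lem:pencil}, put $\nu=\deg D_b$. Then $0<\nu<kd$, because $D_\ast\neq 0$. The classes of the $D_b$, and those of their complements in the fibres of $\lambda$, form $\hG$-invariant curves in $W_\nu$ and in $W_{kd-\nu}$. The definition of $m$ then gives
\begin{equation}\label{eq:2m}
2m\leq kd.
\end{equation}
If $\nu=1$ or $\nu=kd-1$, then $W_1$ is invariant under $\hG$. So is $\Theta$, which is impossible for a principal polarisation. Hence $2\leq\nu\leq kd-2$.

Suppose $k\geq 2$. Since $J$ is simple, $h=0$. Lemma \ref{lem:pencil}(ii) gives $d=1$, so $k\geq 4$. Then \eqref{eq:2m} and Lemma \ref{lem:pencil}(i) give $2(g-1-n)\leq g-3(n-1)$, that is, $g+n\leq 5$. This is absurd.

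Thus $k=1$. We have $d\geq n+1=g-m$ and $d\geq 2m$, so $d\geq 2g/3>5$. By Lemma \ref{lem:pencil}(iii), the group $\Pi$ is transitive on the $\nu$-element subsets of $\Omega$. So each of them equals $D_b$ for the same number $r\geq 1$ of points $b\in\Omega'$. Counting the subsets which contain one or two given points, we find
\[
\sD\sD^{\mathsf t}=r\binom{d-2}{\nu-1}\cdot\mathrm{id}+r\binom{d-2}{\nu-2}\cdot\mathsf U,
\]
where all entries of $\mathsf U$ are $1$. The matrix $\mathsf U$ factors through the trivial representation, so $\HH(\mathsf U)=0$. Comparing with \eqref{eq:N}, we obtain
\[
N=r\binom{d-2}{\nu-1}\geq d-2\geq\frac{2g}{3}-2>\frac g4,
\]
a contradiction.
\end{proof}

\subsection{Descent up to bounded rank}
For an arbitrary curve the line bundle $\OO(S_p)$ need not descend to $C$. We show that the part of $S$ responsible for this is parametrised by a variety whose topology is bounded in terms of $N$ alone.

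\begin{lemma}\label{lem:bounded}
Given $N$ and $M$, there is an integer $\beta$ with the following property. Let $\mathcal X$ be a closed subset of a product of $N$ projective spaces of dimension at most $M$, defined by multihomogeneous equations of total degree $4$. Then $\mathcal X$ is a finite union of smooth irreducible locally closed subvarieties with first Betti number at most $\beta$.
\end{lemma}

\begin{proof}
The number of linearly independent equations is bounded, so these sets are the fibres of finitely many algebraic families. By generic smoothness and noetherian induction, we can partition each base into finitely many locally closed pieces, and the family over each piece into finitely many locally closed subvarieties smooth over it. By Hardt's semialgebraic triviality theorem \cite{Hardt}, the fibres of these smooth morphisms have finitely many homeomorphism types. Take their connected components.
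\end{proof}

\begin{prop}\label{prop:descent}
There is an integer $\beta=\beta(N)$ with the following property. Suppose $g\geq\max(4N,6)$, and let $\ell=e+F$ be as in Proposition \ref{prop:split}. Then there are effective divisors $D^+,D^-\leq I_\ell$ such that
\[
\rk\bigl(\varphi^{-1}-(D^+-D^-)_\ast\bigr)\leq\beta.
\]
\end{prop}

\begin{proof}
We take the integer $\beta$ given by Lemma \ref{lem:bounded} for $M=N(2N+2)$.

\smallskip
\emph{Step 1: reduction to a general $e$.}
Moving $n-3$ points from $F$ into $e$, we can assume $n=3$. Let $Z\subset\Pic^{g-4}C$ be the set of admissible line bundles, and let $U\subset Z\times C^{(2)}$ be the open set where $h^0(e+F)=1$. The divisors $I_{e+F}$ form an algebraic family over $U$. Effective divisors of bounded degree on $C'\times C$ are parametrised by a projective scheme, on which the induced map in homology is locally constant. So the conclusion of the proposition holds on a closed subset of $U$. We may therefore assume that $e$ is a general point of an irreducible component $Z_1$ of $Z$.

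The set $Z$ is open in an intersection of $N$ translates of $W_{g-4}$, so $\dim Z_1\geq g-4N$. On the other hand, $\dim W^r_{g-4}\leq g-4-2r$ by Martens' theorem \cite[Chapter IV, Theorem 5.1]{ACGH}. Hence no translate of $Z_1$ lies in $W^{2N-1}_{g-4}$. We can thus assume that $h^0(e+\tau)\leq 2N-1$ for each of the finitely many $\tau\in J[N^2]$. By Riemann--Roch, $h^0(K_C-\ell+\tau)\leq 2N+2$ for all such $\tau$. Since $\hG\subset J[N^2]$, we get
\begin{equation}\label{eq:h0}
h^0\bigl(\wC,\rho^\ast(K_C-\ell+\tau)\bigr)\leq M\qquad\text{for all }\tau\in J[N^2].
\end{equation}

\smallskip
\emph{Step 2: a bounded parameter space.}
Let $\omega$, $S$, $T$ and $\tau_\gamma$ be as in Proposition \ref{prop:split}. For general $p\in C'$, the effective divisors
\[
X_\gamma(p)=\gamma^\ast S_p+T_p,\qquad\gamma\in G,
\]
define a point $X(p)$ of the product of linear systems $\prod_{\gamma\in G}|\rho^\ast(K_C-\ell+\tau_\gamma)|$. This product does not depend on $p$. The point $X(p)$ lies in the subset $\mathcal X$ of tuples $X=(X_\gamma)$ satisfying the equalities of divisors
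\begin{equation}\label{eq:cocycle}
X_{\gamma+\delta}+\delta^\ast X_0=\delta^\ast X_\gamma+X_\delta\qquad\text{for all }\gamma,\delta\in G.
\end{equation}
Indeed, for $X=X(p)$ both sides equal $(\gamma+\delta)^\ast S_p+\delta^\ast S_p+\delta^\ast T_p+T_p$. In particular the two sides always lie in the same linear system. So \eqref{eq:cocycle} says that two vectors, each quadratic in the homogeneous coordinates, are proportional. These are equations of degree $4$. By \eqref{eq:h0} and Lemma \ref{lem:bounded}, there is a smooth irreducible locally closed subvariety $\mathcal X_0\subset\mathcal X$, with $b_1(\mathcal X_0)\leq\beta$, which contains $X(p)$ for general $p$.

\smallskip
\emph{Step 3: a divisor parametrised by $\mathcal X_0$.}
For $X\in\mathcal X$, consider the divisor $Q=X_0-\min_\gamma X_\gamma$ on $\wC$, where the minimum is taken coefficient by coefficient. By \eqref{eq:cocycle} we have $\delta^\ast(X_\gamma-X_0)=X_{\gamma+\delta}-X_\delta$. Taking the minimum over $\gamma$ gives $\delta^\ast Q=X_\delta-\min_\gamma X_\gamma$. Thus
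\begin{equation}\label{eq:Q}
0\leq Q\leq X_0,\qquad\delta^\ast Q+X_0=Q+X_\delta\quad\text{for all }\delta\in G.
\end{equation}
On a dense open subset of $\mathcal X_0$, this formula defines a morphism to a symmetric product $\wC^{(q)}$. The conditions \eqref{eq:Q} are closed, so they hold on the closure of its graph in $\mathcal X_0\times\wC^{(q)}$. By the first condition this closure is finite over $\mathcal X_0$. It is also birational to the smooth variety $\mathcal X_0$, so it is isomorphic to it. We obtain a morphism
\[
Q\colon\mathcal X_0\to\wC^{(q)}
\]
satisfying \eqref{eq:Q} at every point. (At special points it need not be given by the original formula.)

The map $p\mapsto Q(X(p))$ defines an effective divisor on $C'\times\wC$ with no component of the form $\{p\}\times\wC$. We denote it by $Q$ again. The first homology of a dense open subset of $C'$ surjects onto $H_1(C')$. So the image of $Q_\ast$ lies in the image of $H_1(\mathcal X_0)\to H_1(\Pic^q\wC)$, and
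\begin{equation}\label{eq:rkQ}
\rk Q_\ast\leq\beta.
\end{equation}

\smallskip
\emph{Step 4: descent.}
Remove from $S$ its components of the form $\{p\}\times\wC$; this does not change $S_\ast$. By \eqref{eq:Q}, we have $Q\leq\dv\omega$ and $\delta^\ast Q-Q=\delta^\ast S-S$ for all $\delta$. Hence $S-Q$ is $G$-invariant, and
\[
S-Q=\min_\gamma\gamma^\ast S-\min_\gamma\gamma^\ast Q.
\]
The two minima are invariant effective divisors. As $\rho$ is \'etale, they are the pullbacks of effective divisors $D^+$ and $D^-$ on $C'\times C$. Each minimum is contained in the divisor of every $\gamma^\ast\omega$, hence in the divisor of their average. This average is the pullback of $\sigma_\ell$, so $D^\pm\leq I_\ell$. Finally, Proposition \ref{prop:split}(i) gives
\[
\rho^\ast\bigl(\varphi^{-1}-(D^+-D^-)_\ast\bigr)=Q_\ast.
\]
Since $\rho^\ast$ is injective, \eqref{eq:rkQ} concludes the proof.
\end{proof}

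\subsection{Proof of Theorem \ref{thm:A}}
The next lemma turns a bound on a rank in homology into a bound on the rank of a matrix.

\begin{lemma}\label{lem:small}
Let $\lambda\colon C\to\PP^1$ be as in Lemma \ref{lem:pencil}, and let $W\subset\Q^\Omega$ be a subrepresentation with $\dim\HH(W)\leq 2\beta$. Then $\dim W\leq\max(32k^2,5\beta)$.
\end{lemma}

\begin{proof}
Put $w=\dim W$ and suppose $w>32k^2$. Since $w\leq kd$, we have $d\geq 5$. The fibres of $C\to H$ divide $\Omega$ into $d$ blocks of size $k$. By Lemma \ref{lem:pencil}(iii), the group $\Pi$ is doubly transitive on the blocks.

Let $(E_{xy})$ be the matrix of the orthogonal projection $E$ onto $W$. It is $\Pi$-invariant, so all its diagonal entries equal $a=w/kd$. Moreover $|E_{xy}|\leq a$ and $\sum_yE_{xy}^2=a$. Let $x$ and $y$ lie in different blocks. The stabiliser of $x$ has index $k$ in the stabiliser of its block, so the orbit of $y$ under the stabiliser of $x$ has at least $(d-1)/k$ elements. Therefore
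\begin{equation}\label{eq:entries}
E_{xy}^2\leq\frac{ak}{d-1}=a^2\,\frac{k^2d}{w(d-1)}\leq\frac{a^2}{16}.
\end{equation}

Let $\mu\in\Pi$ act on $\Omega$ with order $o$. The projection onto the $\mu$-invariants is $\frac1o\sum_i\mu^i$. Taking its trace on $W$, we find
\[
\codim W^\mu=\sum_{x\in\Omega}\frac1o\sum_{i=0}^{o-1}\bigl(a-E_{x,\mu^ix}\bigr).
\]
All terms are nonnegative. By \eqref{eq:entries}, those in which $\mu^ix$ is outside the block of $x$ are at least $3a/4$. If the block of $x$ lies in a cycle of length $l$, this happens for a proportion $1-1/l$ of the indices $i$. For $\mu=\mu_z$, the sum of $1-1/l$ over all blocks is the degree of the ramification divisor of $H\to\PP^1$ over $z$. Now sum over $z\in\Sigma$. The Riemann--Hurwitz formula and the inequality $h\geq d-1$ of Lemma \ref{lem:pencil}(ii) give
\[
\sum_{z\in\Sigma}\codim W^{\mu_z}\geq\frac{3ak}{4}\,(2h-2+2d)\geq 3w\,\frac{d-1}{d}\geq\frac{12}{5}\,w.
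\]
By \eqref{eq:euler} we conclude that $2\beta\geq 2w/5$.
\end{proof}

We also record why small homomorphisms come from covers.

\begin{lemma}\label{lem:cover}
Let $\alpha\colon J\to J'$ be a nonzero homomorphism, and suppose that the trace of $\alpha^\dagger\alpha$ on $H_1(C)$ is at most $2t$. Then $\alpha$ factors through $\pi_\ast$ for a cover $\pi\colon C\to H$ with $\deg\pi\leq t$ and $1\leq g(H)\leq 9t^2$.
\end{lemma}

\begin{proof}
Let $H$ be the normalisation of the image under $\alpha$ of an Abel--Jacobi curve. Then $\alpha$ factors through $\pi_\ast$, and
\[
\deg\pi\cdot(\Theta'\cdot\alpha(C))=\alpha^\ast\Theta'\cdot C=\tfrac12\tr(\alpha^\dagger\alpha)\leq t.
\]
As $3\Theta'$ is very ample, $H$ is birational to a projective curve of degree at most $3t$. This bounds its genus.
\end{proof}

\begin{teo}\label{thm:main}
For every $N$ there are integers $g_0$ and $c$ with the following property. Let $\varphi$ be an isometry of index at most $N$ between curves $C$ and $C'$ of genus $g\geq g_0$. Then there are an isomorphism $f\colon C\to C'$ and a sign $\varepsilon$ such that $\varphi-\varepsilon f_\ast$ is either zero or factors through $\pi_\ast$, for a cover $\pi\colon C\to H$ with $\deg\pi\leq c$ and $1\leq g(H)\leq c$.
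\end{teo}

\begin{proof}
It is enough to treat index exactly $N$. With $\beta$ as in Proposition \ref{prop:descent}, put
\[
w=\max\bigl(32(2N+1)^2,\,5\beta\bigr),\qquad g_1=(\beta+w)\,3^{w^2},
\]
and assume $g>g_1$. In particular $g>\max(4N,6,\beta)$.

Take $e$ admissible of degree $m$ and $F$ general, put $\ell=e+F$, and let $\lambda$ be as in Lemma \ref{lem:pencil}. Part (i) of that lemma gives $kn\leq g+n-1$. Since $n\geq g/2N$ by Lemma \ref{lem:exist}, we get $k\leq 2N+1$. By Proposition \ref{prop:descent}, there is a divisor $D$ supported on $I_\ell$ with
\begin{equation}\label{eq:approx}
\rk(\varphi^{-1}-D_\ast)\leq\beta.
\end{equation}
We may assume that $D$ contains no fibres. Since $D_\ast\neq 0$, Section \ref{sec:line} shows that $D$ is supported on a fibre product $C'\times_{\PP^1}C$. Let $\sD\colon\Z^{\Omega'}\to\Z^\Omega$ be its matrix.

Let $W\subset\Q^\Omega$ be the image of the symmetric matrix $\sD\sD^{\mathsf t}-1$. Then $\HH(W)$ is the image of $D_\ast D_\ast^\dagger-1$. This has dimension at most $2\beta$, by \eqref{eq:approx} and because $\varphi$ is an isometry. Lemma \ref{lem:small} gives $\dim W\leq w$.

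For $x,y\in\Omega$, write $x\approx y$ if $[x]-[y]\in W^\perp$. This is a $\Pi$-invariant equivalence relation, so it defines an intermediate cover $C\to C_1\to\PP^1$. The set of classes is the $\Pi$-orbit in $W$ formed by the orthogonal projections of the vectors $[x]$. By Minkowski's lemma, a finite subgroup of $\mathrm{GL}_w(\Q)$ embeds in $\mathrm{GL}_w(\mathbb F_3)$. Hence $C_1\to\PP^1$ has degree at most $3^{w^2}$. It can be branched only at those $z$ for which $\mu_z$ acts nontrivially on $W$, and by \eqref{eq:euler} there are at most $2\beta+2w$ of them. Therefore
\[
g(C_1)\leq g_1<g.
\]
It follows that the equivalence classes, which all have the same size, have at least two elements.

Let $W_1\subset W^\perp$ be the span of the vectors $[x]-[y]$ with $x\approx y$. On $W^\perp$ we have $\sD\sD^{\mathsf t}=1$, so $\sD^{\mathsf t}$ preserves inner products on $W_1$. By transitivity, the sum of the coordinates of $\sD^{\mathsf t}[x]$ does not depend on $x$. Thus, for distinct equivalent $x$ and $y$, the integer vector $\sD^{\mathsf t}([x]-[y])$ has squared length $2$ and coordinate sum $0$. It must have the form $[p]-[p']$, with $p,p'\in\Omega'$.

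Now let $\{x_0,\dots,x_r\}$ be an equivalence class. The vectors $\sD^{\mathsf t}([x_i]-[x_0])$, for $1\leq i\leq r$, have pairwise inner products $1$. So any two of them share their positive term or their negative term, but not both. A vector cannot share its positive term with a second vector and its negative term with a third, since the last two would then share neither. Hence all of them have the same negative term, or all have the same positive term. In other words, there are a sign $\varepsilon$ and a map $f$ from the class to $\Omega'$ such that
\begin{equation}\label{eq:roots}
\sD^{\mathsf t}([x]-[y])=\varepsilon\bigl([f(x)]-[f(y)]\bigr)
\end{equation}
for all $x$ and $y$ in the class. If $r\geq 2$, the pair $(\varepsilon,f)$ is unique. If $r=1$, there is a unique such pair with $\varepsilon=1$, and we choose that one.

By uniqueness and transitivity, $\varepsilon$ is the same for all classes, and the maps $f$ combine into a $\Pi$-equivariant map $\Omega\to\Omega'$. This is a morphism of covers $f\colon C\to C'$. Both curves have genus $g\geq 2$, so $f$ is an isomorphism.

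By \eqref{eq:roots}, we have $D_\ast^\dagger=\varepsilon f_\ast$ on $\HH(W_1)$, which has codimension $2g(C_1)$ in $H_1(C)$. Together with the adjoint of \eqref{eq:approx}, this gives
\[
\rk(\varphi-\varepsilon f_\ast)\leq\beta+2g_1.
\]
The map $\alpha=N(\varphi-\varepsilon f_\ast)$ sends $\Lambda$ to $\Lambda'$, so it is a homomorphism $J\to J'$. Its operator norm for the Hodge metrics is at most $2N$. Hence $\tr(\alpha^\dagger\alpha)\leq 4N^2(\beta+2g_1)$, and Lemma \ref{lem:cover} finishes the proof.
\end{proof}

\section{Applications to abelian subvarieties and Hilbert schemes}

\subsection{Abelian subvarieties of bounded degree}
A principally polarised abelian variety containing an abelian subvariety of degree $2$ has a theta divisor singular in dimension at least $g-4$, just as a Jacobian does \cite{Debarre}. So the following statement cannot be read off from the dimension of the singular locus of $\Theta$.

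\begin{teo}\label{thm:sub}
For every $\delta$ there is an integer $c'$ with the following property. If $g\geq c'$ and $0\neq P\subsetneq J$ is an abelian subvariety of degree at most $\delta$, then $P$ or its complement $P'$ is contained in $\pi^\ast\Pic^0H$, for a cover $\pi\colon C\to H$ with $\deg\pi$ and $g(H)$ at most $c'$.
\end{teo}

\begin{proof}
In this proof, ``bounded'' and ``large'' are meant in terms of $\delta$. The lattice $\Lambda_1=H_1(P,\Z)\oplus H_1(P',\Z)$ has index at most $\delta^2$ in $\Lambda=H_1(C,\Z)$ \cite[\S 12.1]{BL}. Let $\varphi$ act as $1$ on $H_1(P)$ and as $-1$ on $H_1(P')$. It is an isometry of index at most $\delta^2$. By Theorem \ref{thm:main}, for large $g$ there are an automorphism $f$ of $C$ and a sign $\varepsilon$ such that $\psi=\varphi-\varepsilon f_\ast$ has bounded rank.

We claim that one of $f_\ast\pm 1$ has bounded rank. Since $\varphi^2=1$, the rank of $f_\ast^2-1$ is bounded. By Riemann--Hurwitz, a nontrivial automorphism of $C$ fixes a subspace of $H_1(C)$ of dimension at most $g+1$. So $f^2=\mathrm{id}$ for large $g$. If $f=\mathrm{id}$, the claim is clear. Otherwise let $q\colon C\to C_0$ be the quotient by $f$, so that $1+f_\ast=q^\ast q_\ast$ has rank $2g(C_0)$. Modulo $2$, the map $q_\ast$ has corank at most $1$, and its adjoint $q^\ast$ has kernel of dimension at most $1$. Thus $1+f_\ast$ has rank at least $2g(C_0)-2$ on $\Lambda/2\Lambda$. On the other hand, it kills the image of $\Lambda_1\cap\ker\psi$, and this image has bounded codimension in $\Lambda/2\Lambda$. So $g(C_0)$ is bounded, which proves the claim.

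It follows that one of $\varphi\pm 1$ has bounded rank. So one of $P$ and $P'$, say $P$, has bounded dimension. Let $\alpha$ be the orthogonal projection onto $H_1(P)$, multiplied by $[\Lambda:\Lambda_1]$. It is an endomorphism of $J$ with image $P$, and $\tr(\alpha^\dagger\alpha)$ is bounded. By Lemma \ref{lem:cover}, it factors through $\pi_\ast$ for a cover $\pi\colon C\to H$ with $\deg\pi$ and $g(H)$ bounded. Since $\alpha=\alpha^\dagger$, its image lies in the image of $\pi^\ast$.
\end{proof}

\subsection{The Hilbert scheme of a quotient of a Jacobian}
Let $\Hilb_{C/J}$ be the component of the Hilbert scheme of $J$ containing an Abel--Jacobi curve. It is isomorphic to $J$ if $C$ is not hyperelliptic, and to $J\times R_g$ if $C$ is hyperelliptic \cite{Ricolfi}. By their construction, these isomorphisms are equivariant for the translation action of $J$.

Let $\Gamma\subset J$ be a finite subgroup with $\Gamma\cap(C-C)=\{0\}$, so that $C$ embeds in $X=J/\Gamma$. Denote by
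\[
\Hilb^{\circ}_{[C]}(X)\subset\Hilb_X
\]
the open subscheme of all smooth connected curves of genus $g$ homologous to $C$.

\begin{teo}\label{thm:hilb}
Suppose that $J$ has Picard number one and that $|\Gamma|\leq g/4$. Then there is an isomorphism of schemes
\[
\Hilb^{\circ}_{[C]}(X)\,\cong\,
\begin{cases}
X\sqcup X&\text{if $C$ is not hyperelliptic,}\\
X\times R_g&\text{if $C$ is hyperelliptic.}
\end{cases}
\]
\end{teo}

\begin{proof}
Let $C'\subset X$ be a point of $\Hilb^{\circ}_{[C]}(X)$. Its class in $H_2(X)=\bigwedge^2H_1(X)$ is the image of the bivector dual to its intersection form, and the same holds for $C$. The two classes agree and have rank $2g$. So the map $H_1(C')\to H_1(X)=H_1(C)$ is an isometry. Both integral lattices lie in $H_1(X,\Z)$, so its inverse has index at most $|\Gamma|$. By Theorem \ref{thm:linear}, the curve $C'$ is a translate of $C$ or of $-C$.

It remains to find the scheme structure. Projection to $X$ defines a $\Gamma$-invariant morphism $\Hilb_{C/J}\to\Hilb_X$. It is \'etale, because infinitesimal deformations of a curve in $X$ lift uniquely along the \'etale map $J\to X$ once a lift of the curve is chosen. Its fibres on closed points are the $\Gamma$-orbits. Hence $\Hilb_{C/J}/\Gamma$, which is $X$ or $X\times R_g$, is an open subscheme of $\Hilb_X$, and its points are the translates of $C$. The same applies to $-C$. Finally, $-C$ is a translate of $C$ in $X$ if and only if it is one in $J$, and this happens exactly when $C$ is hyperelliptic.
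\end{proof}

\end{document}
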